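\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\sEnd}{\mathcal{E}\mathit{nd}}

\title[Normal Bundles of Rational Curves on Fano Hypersurfaces]{Normal Bundles of Rational Curves of Arbitrary Degree on Fano Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

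\begin{document}

\begin{abstract}
Let $X\subset\P^n$ be a very general complex hypersurface of degree $5\le d\le n$. We prove that every splitting type whose expected dimension exceeds a constant, depending only on $n$, is the normal bundle of a smooth rational curve on $X$. The corresponding stratum of the Hilbert scheme has a generically smooth component of the expected dimension. The degree of the curve is arbitrary. Earlier work treats lines (H. Larson), rational normal curves (Coskun--Riedl, Mioranci), and the balanced splitting type (Ran).
\end{abstract}

\maketitle

\section{Introduction}

The normal bundle of a rational curve is a direct sum of line bundles, whose degrees record how the curve moves. Which degrees occur on a given Fano manifold, and in families of what dimension? This is posed as an open problem in the survey of I. Coskun, E. Larson and I. Vogt \cite{CLV}. In this paper, we prove an existence theorem for Fano hypersurfaces that applies to curves of every degree. We work over $\mathbb C$, apart from one reduction modulo $p$.

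Let $X\subset \P^n$ be a smooth hypersurface of degree $d$, and let $C\subset X$ be a smooth rational curve of degree $e$. Then
\[ N_{C/X}\cong E_{\vec a}:=\bigoplus_{j=1}^{n-2}\cO(a_j),\qquad a_1\ge\cdots\ge a_{n-2},\qquad \sum a_j=e(n+1-d)-2. \]
We call any sequence of integers $\vec a$ satisfying these two numerical conditions a \textit{splitting type in degree $e$}. Let $R_{\vec a}(X)$ be the locally closed subscheme of the Hilbert scheme parametrizing smooth rational curves with normal bundle $E_{\vec a}$. Its \textit{expected dimension} is
\[ \rho(\vec a)=\chi(E_{\vec a})-h^1(\sEnd E_{\vec a})=e(n+1-d)+n-4-\sum_{j<l}\max(0,a_j-a_l-1). \]

In projective space, G. Sacchiero \cite{Sa} found the possible normal bundles of immersed rational curves. The strata have the expected dimension in $\P^3$ \cite{EV}. In higher dimension they can be reducible and can have components of excess dimension \cite{AR,CR18}. See \cite{Iw} for recent work on toric varieties.

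On a general hypersurface, H. Larson \cite{La} showed that the strata of lines have the expected dimension. I. Coskun and E. Riedl \cite{CR} constructed curves with balanced normal bundle in degrees $e\le n$. L. Mioranci \cite{Mi} listed all normal bundles of a rational normal curve on hypersurfaces containing it, and for $d\ge3$ computed the dimension of the family of hypersurfaces realizing each one. In large degree, Z. Ran \cite{Ra20,Ra22} constructed balanced curves for all $e\ge n-1$ when $d=n$, and for infinitely many $e$ when $d<n$.

The arguments of \cite{La,CR,Mi} fix the curve and prescribe its normal bundle by choosing the equation of $X$. For large $e$ the equation has too few coefficients for this. Our main result is that the parameter count predicts existence all the same, up to an additive constant.

\begin{theorem}\label{main} (cf. Section \ref{finalproof})
Let $5\le d\le n$. There is a constant $c=c(n)$ with the following property. Let $X\subset\P^n$ be a very general hypersurface of degree $d$, and let $\vec a$ be a splitting type in any degree $e$ with
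\[ \rho(\vec a)\ge c. \]
Then $X$ contains a smooth rational curve $C$ of degree $e$ with $N_{C/X}\cong E_{\vec a}$, for which the Kodaira--Spencer map $H^0(N_{C/X})\to H^1(\sEnd N_{C/X})$ is surjective. In particular, $R_{\vec a}(X)$ is smooth of dimension $\rho(\vec a)$ at $[C]$.
\end{theorem}

For a fixed $e$, the conclusion holds on a Zariski dense open set of hypersurfaces. A component of the expected dimension can exist only if $\rho(\vec a)\ge0$, so the hypothesis is optimal up to the value of $c$.

For example, on a very general quintic fourfold every triple $a_1\ge a_2\ge a_3$ with $a_1\le a_2+3a_3-c$ occurs. In any dimension, $\cO(a)^{n-3}\oplus\cO(b)$ with $a>b$ has $\rho=(n-2)(b+2)-1$. So it occurs for fixed large $b$ and for all $a>b$ allowed by the degree condition. The theorem settles all but a vanishing proportion of the splitting types with $\rho\ge0$:

\begin{corollary}\label{count} (cf. Section \ref{finalproof})
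For $X$ as above, the number of splitting types $\vec a$ in degree $e$ such that $R_{\vec a}(X)$ has a component of dimension $\rho(\vec a)$ is
\[ \frac{\big((n+1-d)e\big)^{n-3}}{(n-2)\,\big((n-3)!\big)^3}+O(e^{n-4}). \]
\end{corollary}

We do not decide whether $c=0$ works for large $e$, and the proof does not cover $d=3,4$. We make no claim about irreducibility of the strata, or about types with $\rho<0$.

To describe the proof, we set for the rest of the paper
\[ r=n-2,\qquad i=n+1-d,\qquad\text{so that } 1\le i\le r-2. \]
As $e$ grows, the vectors $\vec a/e$ with $\rho(\vec a)\ge0$ fill a simplex. One vertex is balanced, and the others are
\[ \lambda^k=\frac ir\Big(\underbrace{1+\tfrac1k,\ldots,1+\tfrac1k}_{k},\ \underbrace{1-\tfrac1{r-k},\ldots,1-\tfrac1{r-k}}_{r-k}\Big),\qquad 1\le k\le r-1. \]
Most of the work goes into reaching these vertices with bounded error.

\begin{theorem}\label{extremal} (cf. Propositions \ref{lastvertex} and \ref{othervertices})
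Let $X$ be as above and $1\le k\le r-1$. There is an integer $e_k\ge1$ such that, for every large prime $p$, there is an unramified map $f:\P^1\to X$ of degree $pe_k+O(1)$ with the following properties: $H^1(N_f)=0$, the splitting type of $N_f$ is $pe_k\lambda^k+O(1)$, and the Kodaira--Spencer map has cokernel of dimension $O(1)$.
\end{theorem}

We begin with a nodal curve of genus one and low degree. Following \cite{CR,Mi}, we choose a hypersurface with prescribed behavior along it, but now to second order. The universal cover of the curve contains arbitrarily long chains of rational curves. Smoothing them gives the vertex $\lambda^{r-1}$.

For the other vertices we need a subbundle of $f^*T_X$ of large degree that contains the tangent line of the curve. This is a differential equation for $f$. In characteristic $p$, any map composed with Frobenius solves it. We deform such a solution to an unramified one, controlling the obstruction with the Cartier operator, and then lift to characteristic zero. The use of Frobenius to construct rational curves goes back to Mori \cite{Mo}.

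This produces only prime multiples of $e_k\lambda^k$. By Vinogradov's three primes theorem, a bounded number of these curves suffices to approximate any splitting type. We glue them with the comb technique of \cite{KMM,GHS}.

\medskip
\noindent\textbf{Organization of the paper.} Section 2 collects the deformation theory and vanishing results that we need. Section 3 constructs the special hypersurfaces. Sections 4 and 5 prove Theorem \ref{extremal} for $k=r-1$ and for $k\le r-2$, respectively. Section 6 contains the gluing argument and the proof of Theorem \ref{main}.

\section{Preliminaries}

We call $X$ \textit{very general} if its coefficients are algebraically independent over $\mathbb Q$. Any two such hypersurfaces are conjugate under an automorphism of $\mathbb C$. They have every constructible property defined over $\mathbb Q$ that holds on a Zariski dense set of hypersurfaces. The symbol $O(1)$ denotes a quantity bounded in terms of $n$, $d$ and auxiliary choices made once and for all. On $\P^1$, the bundle $\cO(1)$ has degree one. On a curve of genus one in $\P^n$, it denotes the hyperplane bundle.

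\subsection{Deformations of normal bundles}\label{deformations}
Let $f:C\to X$ be an unramified map from a nodal curve to the smooth locus of a hypersurface. Its normal sheaf $N_f$ is a vector bundle of rank $r$. At each node $x$ there is a surjection $N_f\to T^1_x\cong\mathbb C$, which detects whether a first-order deformation smooths $x$. The restriction of $N_f$ to a subcurve is the positive elementary modification of the normal bundle of that subcurve toward the other branches \cite[Corollary 3.2]{HH}.

We will equip $f$ with a datum $\xi$, either a flag in $N_f$ or a homomorphism from $N_f$ to a vector bundle. In both cases $\xi$ is a section over $C$ of a smooth scheme over the universal curve. Let $V$ be the pullback by $\xi$ of the relative tangent bundle. The obstruction to extending $\xi$ along a first-order deformation of $(X,f)$ is a class in $H^1(V)$, linear in the deformation.

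We call $(f,\xi)$ \textit{unobstructed} if $H^1(N_f)=0$ and the obstruction map $H^0(N_f)\to H^1(V)$ is surjective. This is an open condition. It implies that the space of triples $(X,f,\xi)$ is smooth over the space of hypersurfaces, of relative dimension $\chi(N_f)+\chi(V)$. Indeed, it is cut out by $h^1(V)$ equations in a smooth space of relative dimension $h^0(N_f)+h^0(V)$, and their differential is the obstruction map.

For $C=\P^1$, the \textit{defect} of $f$ is the dimension of the cokernel of the Kodaira--Spencer map
\[ \kappa_f:H^0(N_f)\longrightarrow H^1(\sEnd N_f). \]
We call $f$ \textit{versal} if $H^1(N_f)=0$ and the defect is zero. Then the deformation space of $f$ is smooth over the versal deformation space of $N_f$. Recall that $E_{\vec b}$ deforms to $E_{\vec a}$ if they have the same degree and $b_1+\cdots+b_k\ge a_1+\cdots+a_k$ for all $k$. In that case, a smooth versal curve of type $\vec b$ deforms to a smooth versal curve of type $\vec a$.

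\begin{lemma}\label{recognize}
Let $f:\P^1\to X$ be unramified of degree $e$ and splitting type $\vec a$, and let $\beta:N_f\to\cO(b)^{r-k}$ be generically surjective. Suppose that $a_1\le e\lambda^k_1+O(1)$ and $b\le e\lambda^k_r+O(1)$. Suppose also that the elements of $H^0(N_f)$ along which $\beta$ extends form a subspace of dimension $O(1)$. Then $\vec a=e\lambda^k+O(1)$, and the defect of $f$ is $O(1)$.
\end{lemma}

\begin{proof}
Generic surjectivity gives $a_{k+1}\le b$, so $a_j\le e\lambda^k_j+O(1)$ for all $j$. The two sides sum to $ie-2$ and $ie+O(1)$, which proves the first claim. Since
\begin{equation}\label{gap}
\lambda^k_k-\lambda^k_{k+1}=\frac{i}{k(r-k)},
\end{equation}
both $h^0(N_f)$ and $h^1(\sEnd N_f)$ equal $ie+O(1)$. Finally, $\beta$ extends along every element of $\ker\kappa_f$, so this kernel has bounded dimension.
\end{proof}

\subsection{Very free curves}\label{jets}
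We use the following standard fact \cite{KMM}, \cite[IV.3]{Ko}, \cite{HT}. Let $X$ be a complex Fano manifold and $Z\subset\P^1$ a finite subscheme. Then every map $Z\to X$ extends to a map $f:\P^1\to X$ with $f^*T_X(-Z)$ ample. Suppose moreover that $\dim X\ge3$, and that $Z\to X$ is an embedding with length at least two at each point. Then a general such $f$ is an embedding, and away from $Z$ it misses any given curve \cite[II.3.7, II.3.14]{Ko}.

\subsection{Nodal curves of genus one}
Let $\Gamma\subset\P^n$ be a nodal curve with ideal sheaf $\cI$ and normal bundle $N$. Consider the maps
\begin{equation}\label{restriction}
H^0(\cI^j(d))\longrightarrow H^0\big(\Sym^jN^*\otimes\cO(d)\big).
\end{equation}
For $j=1$ this is the map $F\mapsto\psi_F\in\Hom(N,\cO(d))$ of \cite{CR,Mi}. If $X=V(F)$ is smooth along $\Gamma$, then $N_{\Gamma/X}=\ker\psi_F$. For $j=2$ we write the map as $G\mapsto\Hess G$, and regard $\Hess G$ as a symmetric bilinear form. As in \cite{CR}, we prove surjectivity by degenerating to a union of lines.

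\begin{lemma}\label{curve}
Let $5\le d\le n$ and $e\ge4$. Assume that $e\le n+1$, or that $d\ge6$ and $e\le2n-4$. Then there is an irreducible rational curve $\Gamma\subset\P^n$ of degree $e$ with one node such that:
\begin{enumerate}[label=(\alph*)]
\item $H^1(\cI^j(d))=0$ for $j\le3$, so that \eqref{restriction} is surjective for $j\le2$;
\item $N^*(2)$ is globally generated;
\item the normal bundle $N'$ of a general projection of $\Gamma$ to $\P^3$ satisfies $H^0(N'(-2)\otimes L)=H^1(N'(-2)\otimes L)=0$ for a general line bundle $L$ of degree zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ first be a cycle of $e$ lines with general vertices $v_j$, $j\in\mathbb Z/e$. Since $H^1(T_{\P^n}|_\Gamma)=0$, we can smooth all nodes but one. By semicontinuity, it is enough to prove (a) and (c) for the cycle, and to show that $H^1(\cI(2))=0$ and that $H^0(\cI(2))$ generates $N^*(2)$. By induction on $j$, part (a) is equivalent to the surjectivity of \eqref{restriction} for $j=0,1,2$.

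Any four consecutive vertices remain independent in $\P^3$, so $N'(-2)$ is trivial on each side. It is therefore given by a monodromy matrix, and (c) holds for all but finitely many $L$ of multidegree zero.

Suppose that $e\le n+1$, and take the $v_j$ to be coordinate points. The assertions about quadrics are then clear. Let $\sigma\ne0$ be a section of $\cI^j/\cI^{j+1}(d)$ that is an eigenvector of the torus, with weight $w$. Suppose that $\sigma$ is nonzero on the side $\overline{v_lv_{l+1}}$. In the charts centered at $v_l$ and $v_{l+1}$, it is represented by a multiple of the Laurent monomial $x^w$. Hence $x^w$ is a monomial of degree $d$ with $w_l+w_{l+1}=d-j$.

As $d-j>d/2$, any two sides along which $x^w$ vanishes to order at most $j$ meet. So all these sides pass through a single vertex. Near that vertex, a nonzero multiple of $x^w$ lies in $\cI^j$ and represents $\sigma$. Along every other side, $x^w$ vanishes to order greater than $j$, and $\sigma$ is zero. Thus this multiple of $x^w$ lifts $\sigma$.

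Now suppose that $d\ge6$ and $e\le2n-4$. Project from a side $L=\overline{v_0v_1}$. The sides disjoint from $L$ become a general chain of at most $2n-7$ lines in $\P^{n-2}$. Quadrics cut the complete linear series on such a chain. To see this, add the lines one at a time, and divide the previous lines into two subchains of at most $n-4$ lines. Products of linear forms vanishing on the two subchains give all quadratic forms on the new line that vanish at the node.

Hence a symmetric bilinear form $B$ can be prescribed arbitrarily as a quadric on this chain, independently of $B(v_0,\cdot)$ and $B(v_1,\cdot)$. It follows that $H^1(\cI(2))=0$, so $\cI$ is $3$-regular. It also follows that $H^0(\cI(2))$ induces $2n-4$ independent sections of $N^*(2)|_L\cong\cO^2\oplus\cO(1)^{n-3}$, that is, all of them.

Let $\mathcal K$ be the kernel of the surjection $H^0(\cI(2))\otimes\cO_\Gamma\to N^*(2)$. We have shown that $H^1(\mathcal K|_L)=0$ for every side. So $\mathcal K(2)$ is ample on every side, and $H^1(\mathcal K(m))=0$ for $m\ge2$ by duality. For $j=1,2$, the kernel of
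\[ \Sym^jH^0(\cI(2))\otimes\cO_\Gamma(d-2j)\longrightarrow\Sym^jN^*\otimes\cO(d) \]
is a quotient of a sum of copies of $\mathcal K(d-2j)$. Since $d-2j\ge2$, this map is surjective on global sections, and sections of $\cO_\Gamma(d-2j)$ lift to $\P^n$. This proves (a).
\end{proof}

For $\Gamma$ as in the lemma, $\omega_\Gamma$ is trivial, and every line bundle of positive degree has a section. The universal cover $\widetilde\Gamma$ is an infinite chain of copies $R_j$ of the normalization $R\cong\P^1$, with nodes $x_j=R_j\cap R_{j+1}$. We use the same symbol for a bundle on $\Gamma$ and for its pullback to a subchain.

\section{Hypersurfaces Containing a Nodal Curve}\label{special}

We carry out two constructions at once. They produce a subbundle of the normal bundle and of the tangent bundle, respectively. Fix integers $e$ and $\mu$ in one of the following ways.
\begin{itemize}
\item[(N)] $e$ is the least multiple of $r-1$ with $e\ge4$, and $\mu=ie/(r-1)$. Then $1\le\mu\le e-1$.
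\item[(T)] $e=r$ if $i\ge2$ and $e=2r$ if $i=1$, and $\mu=ie/r$. Then $2\le\mu\le e-2$.
\end{itemize}
Lemma \ref{curve} applies in both cases. Let $\Gamma$ be the curve it provides. Choose general effective divisors $D_1,\ldots,D_{r-1}$ of degree $e-\mu$ on $\Gamma$, and put
\[ \ell_a=\cO(1)(-D_a),\qquad S=\bigoplus_{a=1}^{r-1}\ell_a,\qquad A=\cO(i)\otimes(\det S)^{-1}. \]
Each $\ell_a$ has degree $\mu$. In case (N), $A$ is a general line bundle of degree zero. In case (T), it has degree $\mu$.

\begin{lemma}\label{subbundle}
There is an embedding of $S$ as a subbundle of $N=N_{\Gamma/\P^n}$ whose rank two quotient $P$ satisfies $H^1(P\otimes A^{-1}(-2))=0$, with the following further properties.
\begin{itemize}
\item[(N)] The map $S\to T^1$ at the node is nonzero, and $H^1(P\otimes\ell_a^{-2})=0$ for all $a$.
\item[(T)] The embedding lifts to $T_{\P^n}|_\Gamma$, and the quotient $\widetilde P=T_{\P^n}|_\Gamma/S$ satisfies $H^1(\widetilde P\otimes\ell_a^{-2})=0$ for all $a$.
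\end{itemize}
\end{lemma}

\begin{proof}
A general projection to $\P^3$ gives exact sequences
\[ 0\longrightarrow\cO(1)^{r-1}\longrightarrow\cE\longrightarrow\cE'\longrightarrow0, \]
where $(\cE,\cE')$ is $(N,N')$ or $(T_{\P^n}|_\Gamma,T')$, with $T'=T_{\P^3}|_\Gamma$. Let $\iota:S\to\cO(1)^{r-1}$ be the inclusion. Choose maps $\gamma_a:\ell_a\to\cE'$ that do not vanish at any point of $D_a$. Since $H^1(\cO(D_a))=0$, the map $\gamma=(\gamma_a)$ lifts to $\tilde\gamma:S\to\cE$. We will use $\iota+\epsilon\tilde\gamma$ for general $\epsilon$.

Consider the bundles $\{(x,y)\in\cE\oplus\cE':\bar x=\epsilon y\}$, with the maps $(\iota+\epsilon\tilde\gamma,\gamma)$ from $S$. They degenerate $\iota+\epsilon\tilde\gamma$ to
\[ (\iota,\gamma):S\longrightarrow\cO(1)^{r-1}\oplus\cE'. \]
This limit is a subbundle. Its quotient is the positive modification of $\cE'$ at the points of the $D_a$, in the directions $\gamma_a$. It suffices to verify the vanishings for this modification.

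In case (N), take $\cE'=N'$. By Lemma \ref{curve}(c), $H^1(N'(-2)\otimes L)=0$ if $L=A^{-1}$ or $\deg L>0$. This gives both vanishings. It also shows that $N'\otimes\ell_a^{-1}$ is $0$-regular, hence globally generated. So a general $\gamma_a$ is nonzero along $D_a$ and has nonzero image in $T^1$.

In case (T), take $\cE'=T'$, and also use the induced maps to $N'$. Since $H^1(T'(-1))=0$, the directions of $\gamma_a$ along $D_a$ can be chosen freely. We are therefore modifying in general directions at
\[ (r-1)(e-\mu)=(d-4)e+\mu\ge2\mu+2 \]
general points. Each such modification lowers a nonzero $h^1$ by one.

Fix line bundles $M_1$ and $M_2$ of degrees $-\mu-1$ and $-2\mu-1$, before choosing the points. Then $h^1(N'(-2)\otimes M_1)=2\mu+2$ by Lemma \ref{curve}(c). The globally generated bundle $T'(-1)$ is an extension of $\cO(1)$ by $\cO^2$, so $h^1(T'\otimes M_2)\le2\mu$. Both groups therefore vanish after the modifications. Finally, $M_1$ is a subsheaf of $A^{-1}$, and $M_2$ is a subsheaf of $\ell_a^{-2}$.
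\end{proof}

\begin{lemma}\label{hypersurface}
For a general map $\sigma:A\to P$ there is a hypersurface $X=V(F)$ of degree $d$, containing $\Gamma$ and smooth along it, such that $N_{\Gamma/X}\subset N$ is the preimage of $\sigma(A)$. Moreover, every symmetric form $S\otimes S\to\cO(d)$ is the restriction of $\Hess G$ for some $G\in H^0(\cI^2(d))$.
\end{lemma}

\begin{proof}
By Lemma \ref{subbundle}, $P\otimes A^{-1}$ is $0$-regular, hence globally generated. So $\sigma$ vanishes nowhere, and its cokernel is $\det P\otimes A^{-1}=\cO(d)$. By Lemma \ref{curve}(a), the composition $N\to P\to\cO(d)$ is $\psi_F$ for some $F$. The hypersurface is smooth at the smooth points of $\Gamma$. At the node, $T_{\P^n}$ has nonzero image in $P$, so $dF\ne0$ there for general $\sigma$.

The kernel of $\Sym^2N^*\otimes\cO(d)\to\Sym^2S^*\otimes\cO(d)$ is a quotient of $P^*\otimes N^*(d)\cong P\otimes A^{-1}\otimes N^*$. By Lemma \ref{curve}(b), it is a quotient of a sum of copies of $P\otimes A^{-1}(-2)$, so its $H^1$ vanishes. Now apply Lemma \ref{curve}(a).
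\end{proof}

Replacing $F$ by $F+G$, with $G\in H^0(\cI^2(d))$, changes neither $N_{\Gamma/X}$ nor $T_X|_\Gamma$.

\section{The Last Vertex}

In this section we are in case (N), so $e\lambda^{r-1}=(\mu,\ldots,\mu,0)$.

\begin{proposition}\label{lastvertex}
For every large $m$, a very general hypersurface admits an unramified map $f$ from $\P^1$ of degree $me$ with $H^1(N_f)=0$, splitting type $me\lambda^{r-1}+O(1)$, and defect $O(1)$.
\end{proposition}

\begin{proof}
Let $X=V(F)$ be as in Lemma \ref{hypersurface}, so that $N_{\Gamma/X}$ is an extension of $A$ by $S$.

\smallskip
\textit{Step 1: choosing $F$ to second order.} Let
\[ o_F:H^0(\Gamma,S)\longrightarrow H^1(\Gamma,S^*\otimes A) \]
be the obstruction to extending the subbundle $S$ along a deformation $v\in H^0(S)\subset H^0(N_{\Gamma/X})$. Both spaces have dimension $(r-1)\mu$. We claim that $o_F$ is an isomorphism for a suitable $F$.

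A form $G\in H^0(\cI^2(d))$ vanishes on the first-order deformation of $\Gamma$ given by $v$. On that deformation, $\psi_{F+G}=\psi_F+\epsilon\Hess G(v,\cdot)$. Hence
\[ o_{F+G}(v)=o_F(v)\pm\delta\big(\Hess G(v,\cdot)|_S\big), \]
where $\delta$ denotes the coboundary map for twists of $0\to A\to P\to\cO(d)\to0$.

Take $\Hess G|_S$ diagonal, with entries $h_a\in H^0(\ell_a^{-2}(d))$. The second term is then the direct sum of the cup products with the classes
\[ \delta(h_a)\in H^1(\ell_a^{-2}\otimes A)=H^0(\ell_a^2\otimes A^{-1})^*. \]
These classes are arbitrary, because $H^1(P\otimes\ell_a^{-2})=0$. Let each be a sum of evaluations at $\mu$ general points. Such a sum pairs the $\mu$-dimensional spaces $H^0(\ell_a)$ and $H^0(\ell_a\otimes A^{-1})$ perfectly. So $o_{F+tG}$ is an isomorphism for general $t$. We replace $F$ by $F+tG$.

\smallskip
\textit{Step 2: the infinite chain.} First-order deformations of the pair formed by the curve in $X$ and the subbundle $S$ are the sections of a sheaf of vector spaces $\mathcal M$, with
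\[ 0\longrightarrow S^*\otimes A\longrightarrow\mathcal M\longrightarrow N_{\Gamma/X}\longrightarrow0. \]
This description is local in the analytic topology, so it also holds on $\widetilde\Gamma$. We claim that $\mathcal M$ has no nonzero section supported on finitely many components of $\widetilde\Gamma$.

Suppose that $\eta$ is such a section, supported on a subchain of least possible length. The bundle $A$ is trivial on $\widetilde\Gamma$, so $\eta$ has zero image in $A$. Let $T$ generate the deck group. The sum $\sum_{j\in\mathbb Z}T^j\eta$ descends to a section of $\mathcal M$ on $\Gamma$ with normal field in $S$. It vanishes by Step 1 and because $H^0(S^*\otimes A)=0$. Therefore $\eta'=\sum_{j\ge0}T^j\eta$ is supported on a shorter subchain. As $\eta=\eta'-T\eta'$, this is a contradiction.

\smallskip
\textit{Step 3: finite chains.} Let $C=R_1\cup\cdots\cup R_m$, with its map $f$ to $X$. Then $N_f$ is the kernel of $N_{\Gamma/X}|_C\to T^1_{x_0}\oplus T^1_{x_m}$. Since $S\to T^1$ is nonzero, there is an exact sequence
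\begin{equation}\label{chain}
0\longrightarrow S'\longrightarrow N_f\overset{\xi}{\longrightarrow}\cO_C\longrightarrow0,\qquad S|_C(-x_0-x_m)\subset S'\subset S|_C.
\end{equation}
In particular, $H^1(N_f)=0$ and $h^0(N_f^*)\le r$.

Let $o:H^0(N_f)\to H^1(N_f^*)$ be the obstruction map of $\xi$. An element $v\in\ker o$ lifts to a section of $\mathcal M$ on $C\setminus\{x_0,x_m\}$. Suppose that $v$ vanishes on the first three and the last three components. Near $R_2$ and $R_{m-1}$ the lift is a section of $S^*\otimes A$, which is negative on each component. So the lift vanishes on $R_2$ and $R_{m-1}$. We cut it off there and extend it by zero to $\widetilde\Gamma$. By Step 2, $v=0$. Thus $\dim\ker o=O(1)$.

The source and target of $o$ have dimensions differing by $2r-h^0(N_f^*)$. So the cokernel of $o$ is dual to a subspace $\Phi\subset H^0(N_f\otimes\omega_C)$ of dimension $O(1)$. Choose an effective divisor $D$ of degree $O(1)$ on the smooth locus of $C$, on which no nonzero element of $\Phi$ vanishes. Regard $\xi$ as a map $N_f\to\cO_C(D)$. Then $(f,\xi)$ is unobstructed.

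Put $C'=R_3\cup\cdots\cup R_{m-2}$. After adding to $D$ a bounded number of points on the four remaining components, we may also assume that
\begin{equation}\label{injective}
H^1(C,N_f^*(D))\longrightarrow H^1(C',N_f^*(D)|_{C'})\quad\text{is injective.}
\end{equation}

\smallskip
\textit{Step 4: smoothing the nodes.} The triple $(X,\Gamma,S)$ has a first-order deformation that smooths the node. To construct it, smooth $\Gamma$ in $\P^n$ and extend the $\ell_a$. The embedding $S\to N$ extends because $H^1(N\otimes\ell_a^{-1})=0$. The map $\sigma$ extends because $H^1(P\otimes A^{-1})=0$. Finally, $F$ extends compatibly because $H^1(\cI(d))=H^1(\cI^2(d))=0$.

Pull this deformation back to $\widetilde\Gamma$. Since $\mu\ge1$, there is a section of $S$ supported on $R_j\cup R_{j+1}$ with nonzero image in $T^1_{x_j}$, and it vanishes at all other nodes. Subtract multiples of these sections for $j=0$ and $j=m$, so that $x_0$ and $x_m$ are no longer smoothed.

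The result restricts to a first-order deformation of $(X,f)$ that smooths every node of $C$. On $U=C\setminus(R_1\cup R_m)$ it agrees with the pulled back deformation. So $S$ extends over $U$, and so does $\xi$, because $H^1(\cO_U)=0$. By \eqref{injective}, the map $\xi:N_f\to\cO(D)$ extends over all of $C$.

Thus the smooth space of triples $(X,f,\xi)$ has a tangent vector smoothing every node. This space dominates the space of hypersurfaces, with fibers of dimension $2r+r\deg D=O(1)$. At a general point the domain is $\P^1$, the map $\xi$ is nonzero, and $H^1(N_f)=0$. We also have $a_1\le m\mu$ by semicontinuity. Indeed, by \eqref{chain}, $N_f$ has no sections on the chain after twisting by a line bundle of multidegree $(-\mu-1,-\mu,\ldots,-\mu)$. Lemma \ref{recognize} completes the proof.
\end{proof}

\section{The Other Vertices}

Throughout this section, $1\le k\le r-2$ and $q=r-k\ge2$.

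\subsection{Curves in a Grassmann bundle}
Let $Y_s$ be the bundle of $s$-dimensional subspaces of $T_X$ over the smooth locus of $X=V(F)$. Let $\cS$ and $\cQ$ be its tautological subbundle and quotient bundle. Let $W\subset T_{Y_s}$ be the preimage of $\cS$, so that $T_{Y_s}/W=\cQ$.

A point of $Y_s$ is a point of $X$ together with an $s$-plane in $\P^n$ tangent to $X$ there. We can move the point inside the plane, or move the plane about the point. Differentiating the tangency condition gives
\begin{equation}\label{W}
W=\big\{(v,\alpha)\in\cS\oplus\sHom(\cS,T_{\P^n}/\cS)\ :\ \mathrm{II}(v,\cdot)|_{\cS}+dF\circ\alpha=0\big\},
\end{equation}
where $\mathrm{II}:\Sym^2T_X\to\cO(d)$ is the second fundamental form. Along $\Gamma$, replacing $F$ by $F+G$ with $G\in H^0(\cI^2(d))$ adds $\Hess G$ to $\mathrm{II}$.

\begin{proposition}\label{seed}
Let $X$ be very general. There is a map $g:\P^1\to Y_{k+1}$, lying over a curve of some degree $e_k>0$ in $X$, such that:
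\begin{enumerate}[label=(\alph*)]
\item $g^*W$ is trivial, and $g^*\cQ\cong\cO(e_k\lambda^k_r)^q$;
\item some $w\in H^0(g^*W)$ has nowhere vanishing image $\bar w$ in $g^*\cS$, with quotient $g^*\cS/\bar w\cong\cO(e_k\lambda^k_1)^k$.
\end{enumerate}
\end{proposition}

The tangent line of this curve is not required to lie in $\cS$. In the next subsection, $\bar w$ will take its place. We need a lemma first.

\begin{lemma}\label{theta}
Let $\Theta_1,\ldots,\Theta_{k+1}$ be general effective divisors of degree $\mu$ on $\Gamma$, and let $C\subset\widetilde\Gamma$ be a chain of $m$ components. The cokernel $\cE$ of $\cO_C\to\bigoplus_a\cO_C(\Theta_a)$ satisfies $H^1(\sEnd\cE)=0$.
\end{lemma}

\begin{proof}
Consider pairs $(\varphi,\gamma)$, where $\varphi$ is a two-pointed stable map of genus zero and degree $\mu$ to $\P^k$, and $\gamma\in\mathrm{PGL}_{k+1}$ takes the image of the first marked point to that of the second. These pairs form an irreducible family. Concatenating $\varphi,\gamma\varphi,\ldots,\gamma^{m-1}\varphi$ gives a map from a tree to $\P^k$.

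For a general pair, the domain of $\varphi$ is smooth, and $\gamma$ is diagonal in coordinates that do not vanish at the marked points. By the Euler sequence, the pullback of $T_{\P^k}$ then has the form $\cE$, with $\Theta_a$ cut out by the coordinate hyperplanes. By semicontinuity, it suffices to find one pair for which the pullback of $\sEnd T_{\P^k}$ has no $H^1$.

Let $\varphi$ parametrize $\mu$ consecutive sides of the cycle through the $k+1$ coordinate points, and let $\gamma$ be the corresponding cyclic permutation. On the resulting chain of $m\mu$ lines, $T_{\P^k}(-1)$ is a sum of $k$ line bundles. The $j$-th has degree one on the lines whose position is congruent to $j$ modulo $k$, and degree zero on the others. So each summand of the endomorphism bundle has degree at least $-1$ on every connected subchain. Such a line bundle has no $H^1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{seed}]
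We use case (T) of Section \ref{special}. For $X$ as in Lemma \ref{hypersurface}, the subbundle $S\subset T_X|_\Gamma$ defines a map $\Gamma\to Y_{r-1}$. The quotient $Q=T_X|_\Gamma/S$ has rank two and degree $\mu$. It fits into exact sequences
\begin{equation}\label{Q}
0\to Q\to\widetilde P\to\cO(d)\to0,\qquad 0\to A^{-1}\to Q^*\to\Omega_\Gamma\to0.
\end{equation}
On the normalization $R$, it is an extension of $\cO(\mu-2)$ by $T_R=\cO(2)$. So its summands there have degrees between $0$ and $\mu$.

\smallskip
\textit{Step 1: the quotient.} We show that for general $\sigma$, the bundle $\cQ$ is semistable on every small smoothing of $R_1\cup R_2\to Y_{r-1}$.

If $\mu=2$, the map $\cQ^*\to\Omega$ remains surjective on the smoothing. So $\cQ$ becomes an extension of $\cO(2)$ by $\cO(2)$.

Let $\mu\ge3$. The second sequence in \eqref{Q} is the pushout along $\sigma^*$ of $0\to P^*\to\widetilde P^*\to\Omega_\Gamma\to0$. We have $H^1(\widetilde P\otimes A^{-1})=0$, because $\widetilde P(-1)$ is globally generated and $\mu<e$. Thus $Q^*$ is a general extension in $\Ext^1(\Omega_\Gamma,A^{-1})$.

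To build one such extension, take the balanced bundle of rank two and degree $\mu$ on $R$, with a subbundle $T_R$. Glue its two fibers over the node by a general isomorphism, scaled so that the determinant is $A$. The dual of the glued bundle surjects onto $\Omega_\Gamma/\text{torsion}$. This map lifts to a surjection onto $\Omega_\Gamma$, with kernel $A^{-1}$.

By openness, $Q|_R$ is balanced for general $\sigma$. This proves the claim when $\mu$ is even. When $\mu=2\nu+1$, openness also shows that the two lines at the node given by the summand $\cO(\nu+1)$ are distinct. Then $Q(-\nu-1,-\nu-1)$ has no cohomology on $R_1\cup R_2$, which proves the claim.

\smallskip
\textit{Step 2: the distribution.} By Lemma \ref{hypersurface}, we can make $\mathrm{II}|_S$ diagonal with arbitrary entries $h_a$. By \eqref{W}, we then have $W|_\Gamma=\bigoplus W_a$, where
\[ 0\longrightarrow\ell_a^{-1}\otimes Q\longrightarrow W_a\longrightarrow\ell_a\longrightarrow0. \]
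Up to sign, the class of this extension in $H^1(\ell_a^{-2}\otimes Q)$ is the coboundary of $h_a$ for the first sequence in \eqref{Q}. It is arbitrary, because $H^1(\widetilde P\otimes\ell_a^{-2})=0$.

Choose general divisors $\Theta_a=p_1+\cdots+p_\mu$. Let the class of $W_a$ be the coboundary of a general element $(y_1,\ldots,y_\mu)$ of $\ell_a^{-2}\otimes Q(\Theta_a)|_{\Theta_a}$. Then the inclusion $\ell_a(-\Theta_a)\to\ell_a$ lifts to $W_a$.

Moreover, $W_a|_R$ is trivial. It has degree zero, so we need only check that $H^0(W_a|_R(-1))=0$. The twisted subbundle has no sections, and the coboundary map is given by the pairing
\[ H^0(\cO_R(\mu-1))\times H^0(Q^*|_R(\mu-1))\longrightarrow\mathbb C,\qquad(v,\varphi)\longmapsto\sum_jv(p_j)\varphi(y_j). \]
Both spaces have dimension $\mu$ and the $(p_j,y_j)$ are general, so the pairing is perfect.

\smallskip
\textit{Step 3: the section.} Pull back to a chain $C$ of $m=2kq$ components. There all the $\ell_a$ are isomorphic, and each $\ell_a(-\Theta_a)$ is trivial. The summand $S_1=\ell_1\oplus\cdots\oplus\ell_{k+1}$ of $S$ defines a map $C\to Y_{k+1}$. By \eqref{W}, the pullback of the distribution on $Y_{k+1}$ is an extension of $\bigoplus_{a\le k+1}W_a$ by $\sHom(S_1,S/S_1)$. Hence it is trivial.

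By Step 2, it has a section $w$ whose image $\bar w$ is the canonical section of $S_1\cong\bigoplus\cO_C(\Theta_a)$. This section vanishes nowhere, and $H^1(\sEnd(S_1/\bar w))=0$ by Lemma \ref{theta}. Since sections of a trivial bundle extend, all these properties persist under small deformations of $C\to Y_{k+1}$.

\smallskip
\textit{Step 4: smoothing.} The pullback of $T_{Y_{r-1}}$ is globally generated on each component of $C$, so it has no $H^1$. Hence $C\to Y_{r-1}$ extends over any deformation of $C$ and $X$. First smooth every other node. By Step 1, $\cQ$ becomes semistable on each component. Then smooth the remaining nodes, and move $X$ to a very general hypersurface. The bundle $S$ remains a sum of copies of one line bundle, so its summand $S_1$ extends.

We obtain a map $g_0:\P^1\to X$ of degree $e_k=me$ with
\[ g_0^*T_X\cong S\oplus Q=\cO(\mu')^{r-1}\oplus\cO(\mu'/2)^2,\qquad\mu'=m\mu=ie_k/r. \]
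The pullback of $T_{Y_{r-1}}$ still has no $H^1$. So the Kodaira--Spencer map
\[ H^0(g_0^*T_X)\longrightarrow H^1(S^*\otimes Q)=H^1(\sEnd g_0^*T_X) \]
is surjective, and every small deformation of this bundle comes from a deformation of $g_0$.

Keep $S_1=\cO(\mu')^{k+1}$ fixed, and deform its complement $\cO(\mu')^{q-2}\oplus\cO(\mu'/2)^2$ to $\cO((q-1)\mu'/q)^q$. This gives the map $g$, and (a) holds. The bundle $S_1/\bar w$ is balanced of rank $k$, and its degree $(k+1)\mu'$ is divisible by $k$. So (b) holds as well.
\end{proof}

\subsection{Deforming a Frobenius cover}

\begin{proposition}\label{othervertices}
Theorem \ref{extremal} holds for $1\le k\le r-2$, with $e_k$ as in Proposition \ref{seed}.
\end{proposition}

\begin{proof}
Put $\alpha=e_k\lambda^k_1$ and $\nu=e_k\lambda^k_r$, so that $\alpha>\nu>0$, and let $Q=\cO(\nu)^q$. Write the curve $g$ as a map $g_0:\P^1\to X$ together with a surjection $\beta_0:g_0^*T_X\to Q$ with kernel $g^*\cS$. Let $u$ be the coordinate on this $\P^1$. We have
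\begin{equation}\label{quotient}
g_0^*T_X/\bar w\cong\cO(\alpha)^k\oplus\cO(\nu)^q.
\end{equation}

The pair $(g_0,\beta_0)$ is a section of a bundle over $\P^1$ whose fiber is the total space of $\Omega_X^{\oplus q}$. Its first-order deformations are the sections of a vector bundle $\cT_0$, with
\[ 0\longrightarrow V\longrightarrow\cT_0\longrightarrow g_0^*T_X\longrightarrow0,\qquad V=\sHom(g_0^*T_X,Q). \]
Let $\widehat W\subset\cT_0$ be the preimage of $g^*\cS$. It is an extension of $g^*W$ by $\sEnd Q$, so it is trivial, and $\cT_0/\widehat W=Q$. We lift $w$ to a section of $\widehat W$, again denoted $w$.

In local coordinates on $X$, write an element $b$ of $\cT_0$ as $(x(b),\beta(b))$. The symplectic form of the cotangent bundle gives a pairing on $\cT_0$ with values in $Q$,
\[ [b,b']=\beta(b)\,x(b')-\beta(b')\,x(b). \]
For $b\in V$ we have $[b,w]=b(\bar w)$.

\smallskip
\textit{Step 1: a degenerate solution.} Take a second $\P^1$, with coordinate $z$, and trivialize $\cO(M)$ on it away from $z=\infty$. We choose a very free embedding $f_1:\P^1\to X$ and a map $\beta_1:f_1^*T_X\to\cO(M)^q$ such that $\beta_1\circ df_1=0$ and
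\[ (f_1,\beta_1)(0)=(g_0,\beta_0)(\infty),\qquad\partial_z(f_1,\beta_1)(0)=w(\infty). \]
To see that this is possible, look at the equation $\beta_1f_1'=0$ near $z=0$. It holds at $0$ because $\bar w$ lies in $g^*\cS$. It holds to first order for a suitable value of $f_1''(0)$, because $\beta_0$ is surjective. Take $f_1$ with this $2$-jet, as in Section \ref{jets}. The prescribed $1$-jet of $\beta_1$ then extends to a section of $N_{f_1}^*(M)^q$ for large $M$. We also take $M$ large enough that $N_{f_1}^*(M)$ and $f_1^*\Omega_X(M)$ are globally generated.

All these data are defined over a finitely generated ring. So for every large prime $p$ we have data with the same properties over $K=\overline{\mathbb F}_p$. We work over $K$ until the last paragraph of the proof.

Let $\Fr:\P^1\to\P^1$ be given by $u=t^p$. Put $h=\alpha-\nu$, choose distinct $t_1,\ldots,t_h\in K$, and let $u_j=t_j^p$. Write $D=\sum t_j$ and $D'=\sum u_j$ for the corresponding divisors. Consider the curves
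\[ C_\epsilon=\{z=\epsilon t\}\subset\P^1\times\P^1. \]
The special fiber $C_0$ is the union of $L_t=\{z=0\}$ and $L_z=\{t=\infty\}$. Let $B=\cO(p\nu+h,M)^q$, and identify $B|_{L_t}$ with $(\Fr^*Q)(D)$.

Let $\mathcal P$ be the space of triples $(\epsilon,f,\beta)$, where $f:C_\epsilon\to X$ and $\beta:f^*T_X\to B|_{C_\epsilon}$. It has a point $\pi_0$ with $\epsilon=0$, given by $\Fr^*(g_0,\beta_0)$ on $L_t$ and by $(f_1,\beta_1)$ on $L_z$. The deformations of $\pi_0$ with $\epsilon$ fixed are controlled by a vector bundle $\cT$ on $C_0$, defined like $\cT_0$. We have
\[ \cT|_{L_t}=\Fr^*\cT_0+(\Fr^*V)(D). \]
This bundle is globally generated, and so is $\cT|_{L_z}$. Hence $H^1(\cT)=0$, and $\mathcal P$ is smooth over the $\epsilon$-line at $\pi_0$.

We want to solve the equation
\[ \theta:=\beta\circ df=0\quad\text{in } H^0(C_\epsilon,B\otimes\omega_{C_\epsilon}). \]
These spaces form a vector bundle on $\mathcal P$. Since $d\Fr=0$, the section $\theta$ vanishes at $\pi_0$.

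\smallskip
\textit{Step 2: the linear term.} Take an arc through $\pi_0$ with parameter $\tau$. At the generic point of $L_t$, use \'etale coordinates on $X$ and a frame pulled back from $Q$ to expand $f=\sum\tau^jx^j$ and $\beta=\sum\tau^j\beta^j$. The coefficients have entries in $K(t)$. Those of $x^0$ and $\beta^0$ lie in $K(u)$, so their differentials vanish. Thus
\begin{equation}\label{expansion}
\theta=\tau\,d(\beta^0x^1)+\tau^2\big(\beta^1dx^1+d(\beta^0x^2)\big)+\cdots.
\end{equation}

The Cartier operator $K(t)\,dt\to K(u)\,du$ is $K(u)$-linear. Its kernel consists of the exact forms, and it sends $dt/(t-t_j)$ to $du/(u-u_j)$. Together with restriction to $L_t$, it defines a map
\[ \mathfrak c:H^0(C_0,B\otimes\omega_{C_0})\longrightarrow H:=H^0\big(\P^1,Q\otimes\omega(D'+\infty)\big). \]
We claim that the image of $d\theta$ at $\pi_0$ is $\ker\mathfrak c$. One inclusion follows from \eqref{expansion}.

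For the other, we first show that
\begin{equation}\label{tooth}
d\theta:H^0(L_z,\cT|_{L_z}(-0))\longrightarrow H^0(L_z,B\otimes\omega_{L_z})\quad\text{is surjective.}
\end{equation}
The source and target are the sections of $\cT$ and of $B\otimes\omega_{C_0}$ that vanish on $L_t$. Locally the map is $(x,\dot\beta)\mapsto\dot\beta\,df_1+\beta_1dx$. Since $f_1$ is very free, $x'(0)$ is arbitrary, so we can attain any value at $z=0$. Since $H^1(N_{f_1}^*(M-1))=0$, varying $\dot\beta$ alone gives all forms vanishing at $z=0$. This proves \eqref{tooth}.

Now let $\eta\in\ker\mathfrak c$. Its restriction to $L_t$ is exact and has at most simple poles, so it is regular. It therefore equals $dy$ for some $y\in H^0(\Fr^*Q)$. Since $H^1(\Fr^*\widehat W)=0$, we can lift $y$ to a section of $\Fr^*\cT_0$, and then extend it to a section of $\cT$ on $C_0$. The image of this section under $d\theta$ agrees with $\eta$ on $L_t$. The claim follows from \eqref{tooth}.

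\smallskip
\textit{Step 3: the quadratic term.} Trivialize the target bundle near $\pi_0$, and write $\theta=(\theta_1,\theta_2)$, with values in $\ker\mathfrak c$ and in a complement. The locus $\theta_1=0$ is smooth, with tangent space $\ker d\theta$. On it, $\mathfrak c\theta_2$ vanishes to second order. By \eqref{expansion}, its quadratic term is the map
\[ \mathfrak q:\ker d\theta\longrightarrow H \]
that sends a tangent vector to the Cartier image of $\beta^1dx^1$. In particular, $\mathfrak q$ depends only on the restriction of the tangent vector to $L_t$. We will find a zero of $\mathfrak q$ at which $d\mathfrak q$ is surjective.

A tangent vector to $\mathcal P$ with $\dot\epsilon=1$ restricts to a section of $\cT|_{L_t}$ with a simple pole at $t=\infty$. Substituting $z=\epsilon t$ near the node shows that its leading term is $t\,\partial_z(f_1,\beta_1)(0)=t\,w(\infty)$. After subtracting a section of $\cT$, we may assume that the restriction is exactly $t\Fr^*w$. As $w$ lies in $\widehat W$, the image of this vector under $d\theta$ vanishes on $L_t$. By \eqref{tooth}, we can correct it on $L_z$ to get
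\[ v_0\in\ker d\theta,\qquad\dot\epsilon=1,\qquad v_0|_{L_t}=t\Fr^*w. \]
Since $t\,dt$ is exact for $p>2$, we have $\mathfrak q(v_0)=0$.

Next, let $b_1,\ldots,b_h\in H^0(\widehat W)$ satisfy $b_j(u_j)\in V$. Then $\sum_j\Fr^*b_j/(t-t_j)$ is a regular section of $\cT|_{L_t}$. In the same way, it is the restriction of some $v\in\ker d\theta$. Modulo exact forms, $t\,d\big(1/(t-t_j)\big)$ equals $-dt/(t-t_j)$. Therefore
\[ d\mathfrak q_{v_0}(v)=\Big[\sum_j\frac{b_j}{u-u_j},\,w\Big]\,du. \]

Put $W'=\widehat W+V(D')$. Because $\widehat W$ is trivial, the sums $\sum b_j/(u-u_j)$ are exactly the sections of $W'(-\infty)$. Also, $H=H^0(Q(D'-\infty))\,du$. The map
\[ [\,\cdot\,,w]:W'\longrightarrow Q(D') \]
is surjective already on $V(D')$, since $\bar w$ vanishes nowhere. Its kernel is an extension of $g^*\cS$ by $\sHom(g_0^*T_X/\bar w,Q)(D')$. The first is a quotient of $\widehat W$. The second is globally generated by \eqref{quotient} and the choice of $h$. So the kernel twisted by $\cO(-1)$ has no $H^1$, and $d\mathfrak q_{v_0}$ is surjective.

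Choose formal coordinates on $\{\theta_1=0\}$, and apply Hensel's lemma to the equation $\tau^{-2}\theta_2(\tau v)=0$ at $v=v_0$. We obtain a formal arc in $\{\theta=0\}$ with tangent vector $v_0$. At its generic point, $d\theta$ is surjective. Since $\dot\epsilon=1$, we may use $\epsilon$ as its parameter.

\smallskip
\textit{Step 4: the normal bundle.} Over this arc, the curves $C_\epsilon$ form a regular surface. Consider the derivative of $f$ along the fibers with respect to $z$,
\[ \partial_zf:\cO(0,2)\longrightarrow f^*T_X. \]
Along $L_z$, away from the node, it restricts to $df_1$. Near $L_t\setminus\{\infty\}$ we have $\partial_zf=\epsilon^{-1}\partial_tf$, which is regular and restricts to $\Fr^*\bar w$. Hence $\partial_zf$ extends across the node, where its value is $f_1'(0)\ne0$. So it vanishes nowhere.

Thus $f$ is unramified on the generic fiber. Its normal bundle specializes to a bundle on $C_0$ that restricts to $\cO(p\alpha)^k\oplus\cO(p\nu)^q$ on $L_t$ and to $N_{f_1}$ on $L_z$. By semicontinuity, its largest summand has degree at most $p\alpha+O(1)$. Since $\theta=0$, we also have a generically surjective map
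\[ \beta:N_f\longrightarrow\cO(p\nu+h+M)^q. \]
The degree of $f$ is $pe_k+\deg f_1$.

The space $\mathcal P$ and the section $\theta$ are defined relatively over the $\mathbb Z$-scheme of all smooth hypersurfaces. At the point just constructed, $\{\theta=0\}$ is smooth over that scheme, of relative dimension
\[ 1+\chi(\cT)-\chi(B\otimes\omega_{C_0}). \]
This number does not depend on $p$, because $\deg\cT_0=\deg Q$. Smooth maps are open, and the properties of $(f,\beta)$ found above are open. So they hold for a solution on a very general complex hypersurface, at which the solution space has tangent space of dimension $O(1)$. Lemma \ref{recognize} now gives the splitting type and the defect. Since $\nu>0$, we also get $H^1(N_f)=0$ for large $p$.
\end{proof}

\section{Arbitrary Splitting Types}

From now on $X$ is very general.

\subsection{Gluing}
We show that splitting types can be added, and a bounded defect removed, at bounded cost. The idea of removing obstructions by attaching teeth in general directions comes from \cite{GHS}.

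\begin{proposition}\label{gluing}
Given $h$ and $c_1$, there is an $e_0$ such that for each $e'\ge e_0$ there is an $M$ with the following property. Let $f_1,\ldots,f_h:\P^1\to X$ be unramified maps with distinct images. Suppose that each has defect at most $c_1$, and that each $N_{f_l}$ has no $H^1$ and has at least two summands of positive degree. Let $\vec s$ be the sum of their splitting types, and assume that $s_j-s_{j+1}\ge2M$ for all $j$.

Then $X$ contains a smooth versal rational curve of degree $e'+\sum\deg f_l$ whose splitting type $\vec b$ satisfies $|b_j-s_j|\le M$ for all $j$.
\end{proposition}

\begin{proof}
Write $C_l$ for the domain of $f_l$ and $N_l$ for its normal bundle.

\smallskip
\textit{Step 1: a tree of curves.} Prescribe nonzero tangent vectors at up to $h$ distinct points of $X$. By Section \ref{jets}, they are realized on a finite subscheme $Z$ of a rational curve $B$ with $T_X|_B(-Z)$ ample. Nearby data are realized by deformations of $B$. So by quasi-compactness we can bound $\deg B$ independently of the data.

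The hypersurface $X$ contains free curves of degrees $2$ and $3$, since it contains balanced ones \cite{CR}. We can attach them to $B$ and smooth the union, keeping $Z$ fixed. Hence there is an $e_*$ such that $B$ can be given any degree at least $e_*$.

Attach one such curve to a general point of each of $C_1,\ldots,C_h$, so as to connect them. Attach $c_1+2r$ further curves to each $C_l$, at general points and in general directions. The total degree of these auxiliary curves can be any $e'\ge e_0:=(h(c_1+2r)+1)e_*$.

We get a tree $C$ and an unramified map $f:C\to X$. For general auxiliary curves, the only pairs of distinct points of $C$ with the same image are the finitely many such pairs on $\bigsqcup C_l$. These pairs avoid the nodes.

We have $H^1(f^*T_X)=0$, because $H^1(f_l^*T_X)=0$ and the auxiliary curves are positive enough. The kernel of $N_f\to\bigoplus T^1_x$ is a quotient of $f^*T_X$. So $H^1(N_f)=0$, and some first-order deformation of $f$ smooths all the nodes.

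\smallskip
\textit{Step 2: a flag.} We choose a complete flag in $N_f$. On $C_l$, the bundle $N_l'=N_f|_{C_l}$ is a modification of $N_l$ at a bounded number of points. There we take the flag given by a splitting, with degrees in nonincreasing order.

On an auxiliary curve $B$, the bundle $N_f|_B$ is globally generated, and the flag is prescribed at no more than $h$ nodes. We can therefore choose its first $r-1$ graded pieces successively, with degrees $-(r-1)h,\ldots,-2h,-h$. The last piece has nonnegative degree.

Let $\vec b$ be the vector of total degrees of the graded pieces. Then $|b_j-s_j|\le M$ for some $M$ depending only on $h$, $c_1$ and $e'$.

Let $V$ be the quotient of $\sEnd N_f$ by the endomorphisms preserving the flag. On each $B$ it is an iterated extension of line bundles of degree at least $h$. Hence
\begin{equation}\label{sum}
H^1(C,V)=\bigoplus_lH^1(C_l,V|_{C_l}).
\end{equation}

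\smallskip
\textit{Step 3: the obstruction map.} Let $\Pi$ be empty, or a pair of distinct points with the same image. We claim that the first-order deformations of $f$ that vanish on $\Pi$ and smooth no node surject onto $H^1(C,V)$.

Such deformations can deform each $f_l$ by any section of $N_l$ vanishing on $\Pi\cap C_l$. They can also deform the $1$-jets of the auxiliary curves at the nodes arbitrarily. So they can move the lines along which $N_l$ is modified arbitrarily. By \eqref{sum}, it suffices to show that they induce all of $H^1(\sEnd N_l')$, for each $l$ separately.

Let $U\subset H^1(\sEnd N_l)$ be the Kodaira--Spencer image of the sections vanishing on $\Pi\cap C_l$. Its annihilator $U^\perp\subset H^0(\sEnd N_l\otimes\omega)$ has dimension at most $c_1+2r$. Let $\cE=\sEnd N_l\cap\sEnd N_l'$ be the sheaf of endomorphisms of $N_l$ preserving the lines. Deformations of $N_l$ together with the lines are classified by $H^1(\cE)$, and our deformations fill the preimage of $U$ in $H^1(\cE)$.

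Suppose that $\varphi\in H^0(\sEnd N_l'\otimes\omega)$ annihilates the image of this preimage. By Serre duality, $\varphi$ lies in $U^\perp$ as a rational section. It is then a section of $\cE\otimes\omega$, so it preserves all the lines.

A nonzero element of $U^\perp$ is traceless, because $H^0(\omega_{\P^1})=0$. It is therefore not scalar at a general point, and it does not preserve a general line there. So preserving $c_1+2r$ general lines cuts $U^\perp$ down to zero. There are finitely many $\Pi$, so the general choice in Step 1 works for all of them. This proves the claim.

\smallskip
\textit{Step 4: smoothing and embedding.} By Step 3, the flagged curve is unobstructed. Let $\mathcal F$ be its smooth deformation space. We can correct a deformation that smooths all nodes by one that smooths none, so that the flag extends. Thus a general member of $\mathcal F$ has smooth domain.

Let $\Pi=\{p,p'\}$ be a pair with the same image. The two branches lie on a smooth analytic surface germ. Each $N_l$ has two positive summands, so there is a first-order deformation $v$ of $f$ with $v(p')=0$ and with $v(p)$ not tangent to this surface. By Step 3, we can correct $v$ without changing its values on $\Pi$, so that it lifts to a tangent vector of $\mathcal F$.

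Let $y$ be a function vanishing on the surface with $dy(v(p))\ne0$. Along an arc $f_\tau$ in $\mathcal F$ with this tangent vector, $\tau^{-1}y\circ f_\tau$ is regular near $p$ and $p'$. At $\tau=0$ it is nonzero at $p$ and zero at $p'$. So the two branches are disjoint for small $\tau\ne0$. Hence each of the finitely many double points persists only on a proper closed subset of $\mathcal F$, and a general member of $\mathcal F$ is an embedded $\P^1$.

Its normal bundle has an unobstructed flag with graded degrees $\vec b$. These are nonincreasing by the hypothesis on $\vec s$. So the flag splits, the normal bundle is $E_{\vec b}$, and $H^1(\sEnd E_{\vec b})=H^1(V)$. Unobstructedness now says that the curve is versal.
\end{proof}

\subsection{Proof of the main theorem}\label{finalproof}
We use Vinogradov's theorem in the following form \cite[Chapter 3]{Va}: the number of representations of a large odd integer $m$ as a sum of three primes is at least a positive constant times $m^2/(\log m)^3$.

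\begin{proof}[Proof of Theorem \ref{main}]
Let $c_1$ bound the defects in Theorem \ref{extremal}. Let $e_0$ be given by Proposition \ref{gluing} for $h=3(r-1)$. For a splitting type $\vec a$ in degree $e$, set
\[ x_k=\frac{k(r-k)(a_k-a_{k+1})}{i},\qquad x_0=e-\sum_{k=1}^{r-1}x_k,\qquad y_k=x_k+\frac{x_0}{r-1}, \]
so that $\sum y_k=e$. We have
\[ h^1(\sEnd E_{\vec a})=\sum_{j<l}(a_j-a_l)+O(1)=i\sum_{k\ge1}x_k+O(1), \]
and therefore
\begin{equation}\label{rho}
\rho(\vec a)=ix_0+O(1).
\end{equation}
By taking $c$ large, we make $x_0$ and all the $y_k$ as large as we like.

Fix a large constant $L$, and let $m_k$ be the largest odd integer with $m_ke_k\le y_k-L$. Write each $m_k$ as a sum of three primes, and take the three corresponding curves from Theorem \ref{extremal}. Only $O(m_k)$ representations use a prime from a given set of bounded size, or use two primes at bounded distance. So we can arrange that all the primes are large and that the $h$ curves have distinct degrees. In particular, they have distinct images. Each has at least $r-1\ge2$ positive summands.

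Let $e'$ be the difference between $e$ and the sum of their degrees. For a suitable $L$, independent of $\vec a$, we have $e_0\le e'\le O(1)$. The sum of their splitting types is $\vec s=\sum y_k\lambda^k+O(1)$. By \eqref{gap},
\[ s_k-s_{k+1}=(a_k-a_{k+1})+\frac{ix_0}{(r-1)k(r-k)}+O(1). \]

For large $c$, Proposition \ref{gluing} therefore applies. It gives a smooth versal curve of degree exactly $e$, whose type $\vec b$ satisfies $b_k-b_{k+1}\ge a_k-a_{k+1}$ for all $k$. The sequence $\vec b-\vec a$ is then nonincreasing with sum zero, so its partial sums are nonnegative. By Section \ref{deformations}, the curve deforms to a smooth versal curve of type $\vec a$. There are finitely many $d$ for each $n$, so $c$ can be taken to depend only on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{count}]
The types to be counted include those with $\rho\ge c$, and they all have $\rho\ge0$. A type in degree $e$ is determined by its gaps $g_k=a_k-a_{k+1}\ge0$, subject to the congruence $\sum kg_k\equiv ie-2\pmod r$. By \eqref{rho}, either bound on $\rho$ takes the form $\sum k(r-k)g_k\le ie+O(1)$.

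We are thus counting points in a coset of a sublattice of index $r$ in $\mathbb Z^{r-1}$. Up to an error $O(e^{r-2})$, their number is $1/r$ times the volume of the simplex $\{g_k\ge0,\ \sum k(r-k)g_k\le ie\}$. This volume is $(ie)^{r-1}/((r-1)!)^3$.
\end{proof}

\end{document}
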